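# Every large Latin square has a plex of bounded index

Claude

*Autonomous unpublished manuscript*

**Abstract.** A $k$-plex of a Latin square is a set of cells meeting every row, column and symbol exactly $k$ times. Rodney conjectured that every Latin square has a 2-plex, but it was not known whether every large Latin square of order $n$ has a $k$-plex for any $0<k<n$. We prove that there is an absolute constant $k_0$ such that, for each even $k\ge k_0$, every sufficiently large Latin square has a $k$-plex. We also prove that a large Latin square with no transversal has an approximate homomorphism to the circle.

## 1. Introduction

The graph of a Latin square of order $n$ has non-principal eigenvalues $n-3$ and $-3$. Bailey, Cameron, Gavrilyuk and Goryainov [1] classified its equitable partitions for the eigenvalue $n-3$. For the eigenvalue $-3$ the parts are exactly the plexes. They judged a classification to be out of reach, because even the existence questions are famous open problems. Ryser conjectured that every Latin square of odd order has a transversal (a 1-plex). Rodney conjectured that every Latin square has a 2-plex. Wanless [15] conjectured that there is a $k$-plex for every even $k\le n$.

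The best previous results are as follows; see the surveys [12, 16].

* The conjectures of Ryser and Rodney hold for $n\le 9$ (see [5, 16]). They also hold for group tables, by work on soluble groups and the proof of the Hall–Paige conjecture by Wilcox, Evans and Bray.
* Random and quasirandom Latin squares have transversals (Kwan [10]; Eberhard, Manners and Mrazović [4]). Almost all Latin squares decompose into transversals (Bowtell and Montgomery [2]).
* Every large Latin square has a partial transversal with $n-1$ cells (Montgomery [11], improving Keevash, Pokrovskiy, Sudakov and Yepremyan [8]).
* Pula [13] proved both conjectures when cells may have arbitrary signed integer weights.

Pula recorded as open the much weaker question of whether every Latin square has a $k$-plex for *some* $0<k<n$. To my knowledge it has remained open. We answer it for large $n$, with $k$ independent of $n$.

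**Theorem 1.** There is an absolute constant $k_0$ such that, for every even $k\ge k_0$ and every $n\ge n_0(k)$, every Latin square of order $n$ has a $k$-plex. Equivalently, its graph has an equitable partition with quotient matrix
$$\begin{pmatrix}3k-3&3n-3k\\ 3k&3n-3k-3\end{pmatrix}.$$

Cyclic groups of even order have no $k$-plex for odd $k$ [15]. So Theorem 1 determines, with finitely many exceptions, the values of $k$ for which all large Latin squares have a $k$-plex. Our $k_0$ is very large, and we do not prove the case $k=2$.

The method also confines possible large counterexamples to Ryser's conjecture to a structured class. Write $\langle t\rangle$ for the distance from $t$ to the nearest integer.

**Theorem 2.** Fix $0<\alpha<10^{-4}$ and let $n$ be large. Suppose a Latin square of order $n$ has no transversal. Then, after deleting at most $n^{1-\alpha}$ rows, columns and symbols, there is a map $\theta$ from the remaining ones to $\mathbb R/\mathbb Z$ such that
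$$\langle\theta(r)+\theta(c)+\theta(s)\rangle\le n^{2\alpha-1}\quad\text{for every remaining cell }(r,c,s),$$
and $\langle\theta(p)-\theta(q)\rangle\ge1/4$ for some two remaining symbols $p,q$.

**Outline.** Sections 2 and 3 show that, once a few exceptional lines are deleted, only two obstructions remain. One lies in a finite abelian group and the other in a circle. Section 4 covers the exceptional lines so that the first obstruction vanishes. Section 5 deals with the circle by linear programming duality. The idea of detecting approximate abelian structure in order to build absorbers is Montgomery's [11], although we use none of his results.

## 2. Integer combinations of cells

View the square as a 3-partite hypergraph $(V,E)$. Its vertices are the rows, columns and symbols, and its edges are the cells. The *line* of a vertex is the set of cells containing it. We identify sets with their indicator vectors. For $x\in\mathbb R^E$ put $\partial x(v)=\sum_{e\ni v}x(e)$. Write $|x|$ and $|x|_\infty$ for the $\ell^1$ and $\ell^\infty$ norms. A vector on $V$ is *balanced* if its sums over the three parts agree.

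Throughout, $n$ is large, while $k$ and all exponents are fixed. Implied constants may depend on the fixed quantities. We write $X\lesssim Y$ for $X\le(\log n)^{O(1)}Y$, and "whp" means with probability $1-o(1)$.

A subhypergraph $H=(V_H,E_H)$ is *$\eta$-dense* if $|V\setminus V_H|\le\eta n$ and all its degrees are at least $(1-\eta)n$. It is *dense* if it is $n^{-\gamma}$-dense for a fixed $\gamma>0$. Put $\Lambda_H=\partial\mathbb Z^{E_H}$, and let $G_H$ be the group of balanced vectors in $\mathbb Z^{V_H}$ modulo $\Lambda_H$. Define
$$\|b\|=\min\{|x|:x\in\mathbb Z^{E_H},\ \partial x=b\},$$
with $\|b\|=\infty$ if $b\notin\Lambda_H$. A *difference* is a vector $u-u'$ with $u,u'$ in the same part. A *token* is an ordered pair $(p,q)$ of symbols of $H$, regarded as $p-q$.

**Lemma 3.** Let $H$ be dense.

(a) For balanced $b\in\mathbb R^{V_H}$ there is $g\in\mathbb R^{V_H}$, with $|g|=O(|b|/n)$ and $|g|_\infty=O(|b|_\infty/n)$, such that $x(e)=\sum_{v\in e}g(v)$, for $e\in E_H$, satisfies $\partial x=b$.

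(b) For balanced $b\in\mathbb Z^{V_H}$ there are at least $n/2$ tokens $(p,q)$, with distinct $p$'s and distinct $q$'s, such that $\|b-(p-q)\|=O(|b|+1)$. Hence $|G_H|\le 2n$. Also, among more than $2n$ such vectors with $|b|\le M$, some two satisfy $\|b-b'\|=O(M+1)$.

*Proof.* Let $H$ be $\eta$-dense.

(a) If the part sums equal $\beta$, try $g(v)=b(v)/n-2\beta/(3n^2)$. On the whole square this is exact. On $H$ the error is balanced and is at most $5\eta$ times $b$ in both norms. Iterate on the error.

(b) Given $u-u'$, each $v$ in a second part gives cells $uvw$ and $u'vw'$. For all but $O(\eta n)$ choices of $v$, both cells lie in $H$, and then $\|(u-u')-(w'-w)\|\le2$. Call this a *transport*. The maps $v\mapsto w$ and $v\mapsto w'$ are bijections.

Thus any two differences can be transported to a part containing neither, so that they become $w_1-w_2$ and $w_2-w_3$. Their sum is then a single difference. After subtracting a multiple of a cell, $b$ is a sum of $O(|b|)$ differences. Merge them one at a time and transport the result to the symbols. The last two assertions follow because there are at most $n^2$ tokens. ∎

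**Lemma 4.** Let $H$ be dense. There are $B\subseteq V_H$ and cells $e_1,\dots,e_J$ of $H$, with $|B|,J\lesssim1$, and linear maps $\varphi:\mathbb Z^{V_H}\to\mathbb Z^B$ and $\chi:\mathbb Z^{E_H}\to\mathbb Z^J$, such that $\varphi$ fixes $\mathbb Z^B$ and
$$|\varphi b|\lesssim|b|,\qquad \|b-\varphi b\|\lesssim|b|,\qquad|\chi(x)|_\infty\le|x|,\qquad\varphi\partial x=\sum_j\chi_j(x)\,\varphi\partial e_j .$$

*Proof.* Fix a cell $o$ of $H$, and let $o_v$ be its vertex in the part of $v$. Choose a maximal set $B_0\subseteq V_H$ such that every nontrivial $\{0,\pm1\}$-combination of the vectors $v-o_v$, $v\in B_0$, has norm greater than $\log^2n$. Lemma 3(b), applied to subset sums, gives $|B_0|\le\log_2(2n)$. Put $B=B_0\cup o$. By maximality each $v\notin B$ has some $\varphi v\in\mathbb Z^B$ with $|\varphi v|=O(\log n)$ and $\|v-\varphi v\|\le\log^2n$.

Next choose a maximal family of cells $e_j$ for which the vectors $\varphi\partial e_j$ have distinct subset sums. Then $2^J\le(J\log n)^{O(\log n)}$, so $J\lesssim1$. By maximality every $\varphi\partial e$ is a $\{0,\pm1\}$-combination of these vectors. This defines $\chi(e)$. ∎

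**Lemma 5.** Let $H$ be dense. There are $D=D(H)\ge1$ and $\delta\in\mathbb R^{E_H}$, with $\partial\delta=0$ and $|\delta|_\infty\lesssim1/D$, such that $\vartheta(\partial x)=\delta\cdot x$ defines a homomorphism $\vartheta:\Lambda_H\to\mathbb R/\mathbb Z$, and:

1. $\|b\|\lesssim|b|+n^{2/3}+D\langle\vartheta(b)\rangle$ for all $b\in\Lambda_H$;
2. $D\,|G_H|\lesssim n$;
3. every point of $\mathbb R/\mathbb Z$ is within distance $\lesssim1/D$ of $\vartheta(b)$ for some $b\in\Lambda_H$ with $|b|\lesssim1$.

*Proof.* Identify $\mathbb Z^J$ with the vectors supported on $e_1,\dots,e_J$. Let $K\subseteq\mathbb Z^J$ be the kernel of $\varphi\partial$, and let $K_{\mathbb R}$ be its real span. For $a\in K_{\mathbb R}$ put $b_a=\varphi\partial\lfloor a\rfloor$. Then $b_a\in\Lambda_H$ and $|b_a|\lesssim1$.

There is $p$ with $1\le p\lesssim1$ such that

> (∗) any set of points of $K_{\mathbb R}$ at mutual distances greater than $p$ modulo $K$ has size at most $2n/|G_H|$.

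Indeed, given more points than this, add to each $b_a$ a token from each class of $G_H$ and apply Lemma 3(b). This gives distinct $a,a'$ with $b_a-b_{a'}=\partial y$ and $|y|\lesssim1$. Applying $\varphi$ gives $\lfloor a\rfloor-\lfloor a'\rfloor-\chi(y)\in K$, which proves (∗).

Start with the subspace $K_0=\{0\}$. While the projection of $K$ onto $K_0^\perp$ has a nonzero vector of Euclidean length at most $n^{2/3}$, enlarge $K_0$ by a preimage of that vector in $K$. At the end, every point of $K_0$ is within $Jn^{2/3}$ of $K$. The projected lattice has rank at most one. Otherwise its span contains a two-dimensional disc of radius $n^{2/3}/4$, and a grid in this disc contradicts (∗).

If the rank is zero, put $\delta=0$ and $D=1$. Otherwise let $u$ generate the projected lattice, let $D$ be its Euclidean length, and put $\delta(e)=\chi(e)\cdot u/D^2$. If $x$ is integral and $\partial x=0$, then $\chi(x)\in K$, so $\vartheta$ is well defined. Item 2 follows from (∗). For item 3 take $a=tu$ and write $b_a=\partial y$. Then $\chi(y)-\lfloor a\rfloor\in K$, so $\langle\vartheta(b_a)-t\rangle\lesssim 1/D$.

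For item 1 let $b=\partial x$. Lemma 3(a) gives a real $y$ with $\partial y=b$ and $|y|=O(|b|)$. Then $\chi(x-y)\in K_{\mathbb R}$. Hence some $a\in K$ satisfies
$$|\chi(x)-a|\lesssim|b|+n^{2/3}+D\langle\delta\cdot x\rangle .$$
Now use $\varphi b=\varphi\partial(\chi(x)-a)$ and Lemma 4.

Finally, Lemma 3(a) lets us subtract $\sum_{v\in e}g(v)$ from $\delta(e)$, with $|g|_\infty\lesssim 1/D$, to make $\partial\delta=0$. This changes $\vartheta(b)$ by $g\cdot b$, so all assertions persist. ∎

## 3. Absorption

A *network* is a list of signed cells, called nodes, in which some of the node–vertex incidences are paired into *links*. A link joins a positive and a negative node at a common vertex, called its *label*. The unpaired incidences are the *legs*, recorded as signed vertices. A network is *proper* if its labels are distinct from each other and from the vertices of its legs.

A *cherry* consists of two distinct cells of opposite signs, linked at a common vertex. Call $H$ *$\kappa$-robust* if, for every cherry in $H$ and every set $U$ of at most $\kappa$ vertices, $H$ has a proper network with the same four legs, at most $\log^2n$ nodes, and no label in $U$.

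**Lemma 6.** Let $H$ be dense and $\kappa=n^{1-\alpha}$ with $0<\alpha<1$. Then $H$ can be made $\kappa$-robust by deleting $\lesssim\kappa$ vertices.

*Proof.* While robustness fails for a cherry $Q_i$ and a set $U_i$, delete $U_i$ and the vertices of $Q_i$. Suppose this happens $q=\lceil\log^4n\rceil$ times, and call the deleted vertices *used*.

We will find a proper network in $H$ with $O(\log n)$ nodes and unused labels, whose legs are those of a nontrivial $\{0,\pm1\}$-combination of the $Q_i$. Take the least $i$ that occurs, and cancel the other legs by attaching the corresponding cherries. The result contradicts the choice of $Q_i$ and $U_i$.

The legs of $Q_i$ form two differences. If one is a difference of rows, transport it to the columns through three unused vertices, and declare these used. Call the resulting sum of two differences $b_i$. It suffices to realise a combination of the $b_i$, since the transports can then be attached.

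A *state* is a pair $(c,s)$ of an unused column and an unused symbol. Define two operations.

* A *shuffle* chooses rows $r_1,r_2$. It takes the positive cells $r_1cs_1$ and $r_2c_2s$, and the negative cells $r_2c's_1$ and $r_1c_2s'$. It leads to $(c',s')$.
* A *shift* by a difference of columns $u-u'$ takes the positive cell $rus$ and the negative cell $ru's'$. It leads to $(c,s')$. A shift by a difference of symbols changes $c$ in the same way.

A *move* for $+b_i$ is a shuffle, shift, shuffle, shift and shuffle, using the two differences in $b_i$. Moves for $-b_i$ are the reverses of these, with all signs changed. A move from $(c,s)$ to $(c^*,s^*)$ is a network with legs $c+s\pm b_i-c^*-s^*$. There are $\Delta=2qn^6$ moves from each state. Call a move *valid* if its cells lie in $H$, and its labels and $c,s,c^*,s^*$ are distinct and unused.

Choose the six rows at random. Each vertex created by a shuffle, or by the shift following it, is uniform given everything before the shuffle. Moreover, each of $c'$, $s'$ and the vertices created by the shift is uniform given $r_1$, and also given $r_2$. A shift always changes the coordinate it acts on. So each possible coincidence has probability $O(1/n)$. Each cell is uniform on a line or on $E$. Therefore a proportion $1-o(1)$ of the moves from any state are valid.

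The matrix $A$ counting valid moves between states is thus symmetric, with row sums in $[\Delta/2,\Delta]$. The *marks* of a move are its index $i$, its labels, and $c,s$. By reversal, only $O(\Delta/q)$ moves ending at a given state carry a given mark. A closed walk with no repeated mark gives the required network.

We find one by the counting method of Janzer [7]. Put $\ell=\lceil\log n\rceil$ and $h_j=\operatorname{tr}A^{2j}$. There are at most $n^2$ states and $h_\ell\ge(\Delta/2)^{2\ell}$. Hölder's inequality gives
$$h_{\ell-1}\le n^{2/\ell}h_\ell^{1-1/\ell}=O(h_\ell/\Delta^2).$$
A closed $2\ell$-walk with a repeated mark can be rotated so that its first move $f:x\to x'$ shares a mark with one of the next $\ell$ moves. Let $n_f(y)$ count the $\ell$-walks from $x'$ to $y$ that share a mark with $f$. Then
$$\sum_{f,y}n_f(y)^2\le\sum_{x',y}A^\ell(x',y)\sum_{f\text{ ending at }x'}n_f(y)=O(\ell\Delta h_\ell/q).$$
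By Cauchy–Schwarz, the number of closed $2\ell$-walks with a repeated mark is at most
$$2\ell\sum_{f,y}n_f(y)A^{\ell-1}(y,x)=O\big(\ell\,(\ell\Delta h_\ell/q)^{1/2}(\Delta h_{\ell-1})^{1/2}\big)=o(h_\ell).$$
So some closed $2\ell$-walk has no repeated mark. ∎

In Lemmas 7–9, $H$ is dense and $\kappa$-robust, and
$$\kappa=n^{1-\alpha},\qquad\rho=n^{1-\beta},\qquad0<\alpha<\beta\le c_0/4,\qquad c_0=1/2000 .$$

**Lemma 7.** Let $T,U\subseteq V_H$ with $\|T\|\lesssim1$ and $|U|\le\kappa/2$. There is $I\subseteq V_H\setminus(T\cup U)$ with $|I|\lesssim1$ such that both $I$ and $I\cup T$ have perfect matchings in $H$.

*Proof.* Write $T=\partial x$ with $|x|\lesssim1$, and form a network with legs $T$. We remove its original links one at a time.

If such a link joins distinct cells, use robustness to replace that cherry by a network with the same legs, whose labels are new and lie outside $T\cup U$. If it joins two copies of one cell, delete both copies and splice the incidences left at their other vertices. This splicing never involves a new label, because each new label occurs on only one link.

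At the end all labels are new and distinct. Let $I$ be the set of labels. The negative nodes partition $I$, and the positive nodes partition $I\cup T$. ∎

The next lemma is a form of distributive absorption (see [12]). It uses Valiant's superconcentrators [14]. For each $N$ there is an acyclic digraph with $N$ sources, $N$ sinks and $O(N)$ vertices and arcs, in which any $j$ sources can be joined to any $j$ sinks by $j$ disjoint paths.

**Lemma 8.** Let $X\subseteq V_H$ with $|X|\le\rho$. There is $A\subseteq V_H\setminus X$ with $|A|\lesssim\rho$ such that $A\cup L$ has a perfect matching in $H$ whenever $L\subseteq X$ and $\|L\|\le\rho$.

*Proof.* Use Lemma 4. A *copy of $-v$* is a pair $\{a,b\}$ with $vab\in E_H$. A *copy of $+v$* is the disjoint union of a copy of $-a$ and a copy of $-b$ for such a pair. We can greedily choose $\lesssim\rho$ copies of prescribed vertices, disjoint from each other and from $X$. All copies below are chosen in this way.

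Call the following sets *blocks*.

* For each $x\in X$: the set consisting of $x$ and one copy for each signed unit term of $-\varphi x$.
* For each $j\le J$ and each sign: $\lceil\rho\rceil$ sets, each consisting of copies for the terms of $\pm\varphi\partial e_j$.

Call the copies chosen so far *terminals*. Add spare terminals so that each $v\in B$ has equally many of each sign.

For each $v\in B$, take a superconcentrator whose sources are the $+v$ terminals and whose sinks are the $-v$ terminals. Give each internal vertex a copy of $+v$ and a copy of $-v$, and make their union a block. For each arc, make a block from the $+v$ copy at its tail and the $-v$ copy at its head. If equally many terminals of each sign are removed, disjoint paths show that the remaining copies can be partitioned into blocks.

Every block $T$ has $\|T\|\lesssim1$. Give the blocks disjoint new sets $I_T$ by Lemma 7, and let $A$ be the union of all copies and all $I_T$.

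Suppose $L=\partial y$ with $|y|\le\rho$. Select the block of each $x\in L$, and $|\chi_j(y)|$ blocks for $e_j$ with the sign of $\chi_j(y)$. Since $\varphi L=\sum_j\chi_j(y)\varphi\partial e_j$, this uses equally many terminals of each sign for each $v$. So the selection extends to a partition of $L$ and all the copies into blocks. Match $I_T\cup T$ for the blocks in this partition, and match $I_T$ for the others. ∎

We use this special case of a theorem of Ehard, Glock and Joos [6, Theorem 1.2]. Let $\Delta$ be large. Let a 3-uniform hypergraph have degrees at most $\Delta$, codegrees at most $1$, and between $3\Delta^{3/2}$ and $\Delta^4$ edges. Given two edge weightings with values in $[1,3]$, there is a matching that has, in each weighting, $(1\pm\Delta^{-1/900})/\Delta$ times the total weight.

**Lemma 9.** There are a balanced set $Y\subseteq V_H$ with $|Y|\lesssim\rho$ and a real $t_0$ with $|t_0|\lesssim\rho/D$ such that the following holds. Let $b\in\Lambda_H$ satisfy $Y\le b\le k$ and $|b-Y|\ge n$. Let $w:E_H\to[0,n^{-1/2}]$ vanish on cells inside $Y$ and satisfy $\partial w=b-Y$. Suppose that either

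* $D\le n^{1-\beta'}$ for a fixed $\beta'>\beta$, or
* $\delta\cdot w\equiv\vartheta(b)-t_0\pmod1$.

Then $b=\partial M$ for a set $M\subseteq E_H$.

*Proof.* Choose $X$ at random with $\lceil n^{1-c_0/3}\rceil$ vertices in each part of $H$. Whp every vertex of $H$ lies in at least $n^{1-2c_0/3}/2$ cells of $H$ whose other two vertices are in $X$. Take $A$ from Lemma 8 and put $Y=A\cup X$. Let $t_0$ be the $\delta$-sum of a perfect matching of $A$.

Replace each $v$ by $(b-Y)(v)$ clones. Keep each cell $e$ independently with probability $\sqrt n\,w(e)$, and put it on random clones of its vertices. Whp all degrees are $\sqrt n\pm n^{0.3}$. Apply the quoted theorem with the weights $1$ and, if $\delta\neq0$, $2+\delta/|\delta|_\infty$. Their totals are concentrated by Chernoff's bound. We obtain a set $M_0\subseteq E_H$ with
$$\partial M_0\le b-Y,\qquad|b-Y-\partial M_0|\le n^{1-c_0},\qquad|\delta\cdot(M_0-w)|\le n^{1-c_0}|\delta|_\infty .$$
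Greedily cover each unit of the deficit by a new cell whose other two vertices are unused vertices of $X$. Let $M_1$ be the set of these cells. The unused part of $X$ is
$$L=b-A-\partial M_0-\partial M_1\in\Lambda_H .$$
Under the second hypothesis $D\langle\vartheta(L)\rangle\lesssim n^{1-c_0}$. So under either hypothesis Lemma 5(1) gives $\|L\|\le\rho$. Add a perfect matching of $A\cup L$. It is disjoint from $M_0$, which has no cell inside $Y$, and from $M_1$, whose cells meet $X\setminus L$. ∎

The next lemma supplies the weights $w$.

**Lemma 10.** Let $H$ be $\xi$-dense, where $\xi=n^{-\gamma}=o(\eta^2)$ and $\eta\le1$. Let $b'\in\mathbb Z^{V_H}$ be balanced with $0\le b'\le k$. Let $Y\subseteq T\subseteq V_H$, where $|T|\le\xi n$ and $b'=k$ outside $T$. Let $w^*:E\to[\eta/n,k/(\eta n)]$ satisfy $\partial w^*=k$. Then there is $w\ge0$ on $E_H$, vanishing on cells inside $Y$, such that $\partial w=b'$ and $w=O(1/(\eta n))$. On cells of $H$ that miss $T$ we have $w-w^*=O(\xi/(\eta n))$.

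*Proof.* Delete from $H$ the cells inside $Y$ and the vertices with $b'=0$. On the remaining dense hypergraph take the weights $w^*(e)\prod_{v\in e}(b'(v)/k)$. They are at least $\eta/(k^3n)$, and their degrees are $b'+O(\xi/\eta)$. Correct them by Lemma 3(a). The corrections are $O(\xi/(\eta n))=o(\eta/n)$. ∎

## 4. Covering the exceptional vertices

Let $H$ be dense, and put $Z=V\setminus V_H$ and $E_0=E\setminus E_H$. For a cell $\omega\in E_H$, let $x_\omega$ be the sum of the three lines through $\omega$, minus $n\omega$. As Pula [13] observed, $\partial x_\omega=2$ at every vertex.

The restriction of $x_\omega$ to $E_0$ is a set $N_\omega$. It has degree exactly $2$ on $Z$, and degree at most $2$ outside $\omega$. However, it may have huge degrees at the three vertices of $\omega$. The following proposition removes this defect while preserving a group-valued sum. For a function $g$ on cells we write $g(y)=\sum_ey(e)g(e)$.

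**Proposition 11.** Fix $0<\gamma\le1/2$ and put $\varepsilon=\gamma/1000$. There is $m_0=m_0(\gamma)$ such that the following holds for fixed $m\ge m_0$ and $k=2m$.

Let $H$ be $n^{-\gamma}$-dense, and let $\Omega\subseteq E_H$ have size at least $n^{2-\varepsilon}$. Let $G$ be an abelian group of order at most $n^{1+\varepsilon}$. Let $g:E_0\to G$ and $h:E_0\to[0,\infty)$, and let $\psi:\Omega\to[-1,1]$ have mean $\bar\psi$. Then there are $\omega_1,\dots,\omega_m\in\Omega$ and a set $N\subseteq E_0$ such that:

1. $N$ has degree $k$ on $Z$ and degree less than $k$ on $V_H$;
2. $g(N)=\sum_jg(N_{\omega_j})$;
3. $|\sum_j\psi(\omega_j)-m\bar\psi|\le m_0$;
4. $h(N)\lesssim n^{\varepsilon-1}h(E_0)$.

*Proof.* Let $\omega$ be uniform in $\Omega$. Then $\mathbb P(v\in\omega)\le n^{\varepsilon-1}$ and $\mathbb P(e\in N_\omega)\le3n^{\varepsilon-1}$. Call a cell a *single at $z$* if $z$ is its only vertex in $Z$. Each vertex of $H$ lies in at most $n^{1-\gamma}$ cells of $E_0$. Each vertex of $Z$ lies in at most $n^{1-\gamma}$ non-singles. Also $|E_0|=O(n^{2-\gamma})$.

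We first set aside a few special cells, so that the remaining cells are governed by a real vector space of bounded dimension. The special cells are replaced by direct resampling. The others are chosen at random and then corrected exactly.

### Step 1. Cleaning

The procedure resembles outlier removal [3]. We maintain a set $\Omega'\subseteq\Omega$, a set of *special* cells of $E_0$, and a set $Z_0\subseteq Z$. Initially $\Omega'=\Omega$ and the other two sets are empty. Put $Z'=Z\setminus Z_0$.

The *mass* of a cell is $\pi(e)=\mathbb P(\omega\in\Omega',\,e\in N_\omega)$. A cell is *live* if it has positive mass and is not special. Let $w$ equal $\pi$ on live cells and zero elsewhere.

Whenever the special singles at some $z$ have mass greater than $n^{-\varepsilon}$, we put $z$ in $Z_0$ and make all its cells special. So, as long as $\mathbb P(\Omega')\ge0.9$, the live singles at each $z\in Z'$ have mass in $[1,2]$. Let $\mu_z$ be the distribution on them proportional to $w$.

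A *switch* is an expression $s=e-\sum_{z\in e\cap Z}f_z$, where $e$ is live and $f_z$ is a live single at $z$. Its weight is $\nu(s)=w(e)\prod_zw(f_z)$. Note that $|e\cap Z|\le2$. For a character $\theta:G\to\mathbb R/\mathbb Z$, write $\theta(y)$ for $\theta(g(y))$. Call $\theta$ *tame* if $\langle\theta(s)\rangle\le n^{-\varepsilon}$ for every switch $s$.

Each tame $\theta$ has a real function $u_\theta$, supported on live cells and with mean zero under every $\mu_z$, such that $|u_\theta\cdot s|\le n^{-\varepsilon}$ for all switches and
$$u_\theta\cdot y\equiv\theta(y)\quad\text{for all integer }y\text{ on live cells with }\partial y=0\text{ on }Z.\tag{1}$$
To construct it, choose a live single $b_z$ at each $z\in Z'$. Let $u(e)$ be the small representative of $\theta(e-\sum_{z\in e\cap Z}b_z)$. This satisfies (1). Since $|u\cdot s|\le3n^{-\varepsilon}$, the number $u\cdot s$ is the small representative of $\theta(s)$. Now subtract from $u(e)$ the $\mu_z$-mean of $u$ for each $z\in e\cap Z$.

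Let $\mathcal U$ be the span of the functions $u_\theta$, and let $d$ be its dimension. For $u\in\mathcal U$, the value $u(e)$ is the mean of $u\cdot s$ when the $f_z$ have laws $\mu_z$. So we may also regard $\mathcal U$ as a space of functions on switches. Define
$$\|u\|_w=\sum_ew(e)|u(e)|,\qquad\|y\|_*=\max\{|u\cdot y|:u\in\mathcal U,\ \|u\|_w\le1\},\qquad\ell(e)=\|e\|_* .$$
Jensen's inequality and the triangle inequality give
$$\|u\|_w\le\sum_s\nu(s)|u\cdot s|\le12\|u\|_w.\tag{2}$$
By Auerbach's lemma, $\mathcal U$ has a basis $u_1,\dots,u_d$ of unit vectors whose coordinate functionals have norm one. Hence $\ell\le\sum_i|u_i|$ and $\sum_ew(e)\ell(e)\le d$.

Perform the following steps for as long as one applies.

**(I)** Suppose a non-tame $\theta$ has $\sum_s\nu(s)\langle\theta(s)\rangle^2\le\log^3n$. By averaging, choose live singles $b_z$ with
$$\sum_ew(e)\Big\langle\theta\Big(e-\sum_{z\in e\cap Z}b_z\Big)\Big\rangle^2\le\log^3n .$$
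Make special each $e$ for which this distance exceeds $n^{-2\varepsilon}$. These cells have mass $\lesssim n^{4\varepsilon}$. Afterwards $\langle\theta(s)\rangle\le3n^{-2\varepsilon}$ for all switches.

**(II)** If the cells with $\ell(e)>n^{-\varepsilon}$ contribute more than $n^{-\varepsilon}$ to $\sum w\ell$, make them special. They have mass at most $dn^\varepsilon$.

**(III)** If the $\omega\in\Omega'$ with $\ell(N_\omega)>\log^4n$ contribute more than $1/\log n$ to $\mathbb E[\ell(N_\omega);\Omega']=\sum w\ell$, remove them from $\Omega'$. They have probability at most $d/\log^4n$.

We now bound the number of steps. Each character used in (I) exceeds $n^{-\varepsilon}$ on a switch where all earlier ones are at most $3n^{-2\varepsilon}$. So any $O(\log n)$ of them have distinct subset sums, and (I) occurs at most $\log_2|G|$ times.

Tame characters stay tame. Keep a list, appending a tame character whenever its function on the current switches is outside the span of those listed. For any bounded initial segment of the list, the combinations with integer coefficients in $[0,n^{\varepsilon/2}]$ are distinct. Indeed, consider a difference of two combinations at the time when its last character was listed. On some switch it takes a nonzero real value of modulus less than one. Hence the list has length at most $5/\varepsilon$, and $d\le5/\varepsilon$. Moreover, in all but $10/\varepsilon$ steps, restriction to the surviving switches is an isomorphism from the old $\mathcal U$ to the new one.

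Between these exceptional steps, fix characters $\theta_1,\dots,\theta_d$ giving a basis of $\mathcal U$. Consider the Minkowski sum
$$P=\sum_s\nu(s)\,[-1,1]\,(u_{\theta_1}\cdot s,\dots,u_{\theta_d}\cdot s)\subseteq\mathbb R^d .$$
Nonzero weights are at least $n^{-6}$, and the coordinates lie in $|G|^{-1}\mathbb Z$. So the volume of $P$ is between $n^{-O(1)}$ and $n^{O(1)}$. It never increases.

Suppose a step changes $w$ to $w'$ with $\sum(w-w')\ell\ge\tau$. Then some $u$ with $\|u\|_w=1$ has $\sum(w-w')|u|\ge\tau/d$, and hence $\sum_s(\nu-\nu')(s)|u\cdot s|\ge\tau/d$. So the old body contains $P'+[0,v]$, where $P'$ is the new body and the functional $u$ is at least $\tau/d$ at $v$. By (2), this functional has modulus at most $12$ on $P'$. Considering chords parallel to $v$ gives
$$\operatorname{vol}P\ge\big(1+\tau/(24d)\big)\operatorname{vol}P'.$$
Thus (II) occurs $O(n^\varepsilon\log n)$ times and (III) occurs $O(\log^2n)$ times.

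The procedure therefore ends with $\mathbb P(\Omega')=1-o(1)$. Steps (I) and (II) remove mass $\lesssim n^{4\varepsilon}$. It follows that $|Z_0|\lesssim n^{5\varepsilon}$ and that the special cells have total mass $\lesssim n^{5\varepsilon}$. From now on all notation refers to the final state.

### Step 2. A fractional target

Let $Z_1\supseteq Z_0$ be the set of $z\in Z$ whose special cells have mass at least $n^{-\gamma/2}$. Then $|Z_1|\lesssim n^{\gamma/2+5\varepsilon}$. Put $t=\lceil n^{6\varepsilon}\rceil$.

Ignore those $\omega\in\Omega'$ for which $\ell(N_\omega)>\log^4n$, or $N_\omega$ has more than $t$ special cells, or $N_\omega$ has a cell with two vertices in $Z_1$. The last two events have probability $\lesssim n^{-\varepsilon}$.

Since $d$ is bounded, the remaining $\omega$ split into $\lesssim1$ classes on which $\psi(\omega)$, and $N_\omega$ measured in $\|\cdot\|_*$, vary by at most $1/\log n$. Ignore the smallest classes, of total probability at most $\log^{-5}n$, so that each remaining class has probability $\gtrsim1$. As (III) does not apply, ignoring all these $\omega$ changes the mean of $N_\omega$ by $o(1)$ in $\|\cdot\|_*$. It also changes the mean of $\psi$ by $o(1)$.

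For a class $C_i$, let $w_i$ be the live part of $\mathbb E[N_\omega\mid C_i]$, and let $\psi_i=\mathbb E[\psi\mid C_i]$. By Carathéodory's theorem there are at most $d+2$ classes and convex coefficients $\lambda_i$ with
$$\Big\|\sum\lambda_iw_i-w\Big\|_*=o(1),\qquad\sum\lambda_i\psi_i=\bar\psi+o(1).$$
Choose integers $m_i\ge2$ with sum $m$ and $|m_i-\lambda_im|\le2d+6$. Put
$$W=w/\mathbb P(\Omega')+\sum_i(m_i-\lambda_i)w_i .$$
Then $w\le W\lesssim w$. The total $W$-weight of the singles at any $z\in Z'$ differs from $k$ by $\lesssim n^{-\varepsilon}$. Whenever $m_i$ of the $\omega_j$ lie in $C_i$ for each $i$, conclusion 3 holds, and
$$\Big\|\sum_jN_{\omega_j}-W\Big\|_*=o(1).\tag{3}$$

### Step 3. Resampling the special cells

For each $z\in Z'$ fix a live single $b_z$ with $\ell(b_z)\le\mathbb E_{\mu_z}\ell$. For special $e$ put $g'(e)=g(e)-\sum_{z\in e\cap Z'}g(b_z)$. Put $g'=0$ on other cells.

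**Claim.** Let $C$ be one of the classes and $a\in\{2,3\}$. There are random $\omega_1,\dots,\omega_a\in C$ and a random multiset $F$ of special cells such that:

* $g'(F)=\sum_ig'(N_{\omega_i})$, and $F$ has degree $2a$ on $Z_0$;
* $\mathbb EF(e)\lesssim\pi(e)$ and $\mathbb P(e\in N_{\omega_i})\lesssim\pi(e)$;
* whp $F$ is a set with degrees at most $9$ outside $Z_0$.

*Proof of the Claim.* Consider the special cells that have a given value of $g'$ and at most one vertex in $Z_0$. Group them into *bundles* as follows.

For each $z\in Z_0$, those through $z$ form a bundle with *kernel* $z$ if their mass is at least $n^{20\varepsilon-1}$. From those missing $Z_0$, repeatedly remove all remaining cells through some vertex $v$, as a bundle with kernel $v$, provided their mass is at least $n^{20\varepsilon-1}$. The cells missing $Z_0$ that are left form a bundle without a kernel if their mass is at least $n^{40\varepsilon-1}$.

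Call the cells placed in no bundle *rare*. The construction has three consequences.

* The rare cells with a given value of $g'$ have mass at most $2n^{40\varepsilon-1}$.
* A $\pi$-random cell of a bundle contains a given non-kernel vertex with probability at most $3n^{-19\varepsilon}$.
* There are $\lesssim n^{1-15\varepsilon}$ kernels.

*Case 1: for at least half of $C$, the set $N_\omega$ has no rare cell.* Choose the $\omega_i$ independently and uniformly from these. Replace each special cell of each $N_{\omega_i}$ by an independent $\pi$-random cell of its bundle, and let $F$ consist of the replacements. The first two properties follow at once.

Since $t^2n^{-19\varepsilon}=o(1)$, whp no non-kernel vertex of a replacement lies in another replacement. Whp no $\omega_i$ contains a kernel. Then the replacements are distinct and all degrees are at most $2a$.

*Case 2: for at least half of $C$, the set $N_\omega$ has a rare cell.* Select one such cell $R(\omega)$ for each of these $\omega$. Each cell is selected for only $o(|C|)$ of them. So there are $a$ subsets of $C$, each of size at least $|C|/7$, on which $R$ has disjoint ranges. Choose $\omega_1,\dots,\omega_a$ independently and uniformly from these subsets.

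List the special cells of $N_{\omega_i}$ in fixed positions. There are two positions for each $z\in Z_1$, holding the special cells through $z$, and $t$ positions for the other cells. Unfilled positions are blank, and we also blank out $R(\omega_i)$. A vertex $v\notin Z_1$ occurs in position $j$ with probability $\lesssim p_j$, where $p_j=n^{\varepsilon-1}$ for the first kind of position and $p_j=n^{-\gamma/2}$ for the second. Thus
$$\sum_j\sqrt{p_j}\lesssim n^{6\varepsilon-\gamma/4}.$$
Let $\sigma$ record, for every $i$, whether $R(\omega_i)$ meets $Z_0$ and, if so, its position. It takes at most $t^3$ values.

Fix $i$. Let $X_1,X_2,\dots$ be the list for $\omega_i$, and put $R=R(\omega_{i+1})$, with indices modulo $a$. Define states
$$Y_j=\Big(\sigma,\ g'(R)+\sum_{l\le j}g'(X_l)\Big),\qquad j\ge0 .$$
There are at most $n^{1+19\varepsilon}$ possible states. The cell $R$ is rare and independent of the list. So, for $Y=Y_{j-1}$ or $Y=Y_j$,
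$$\mathbb P(v\in X_j,\ Y=y)\lesssim p_jn^{40\varepsilon-1}\qquad(v\notin Z_1).$$
Hence, outside a set of states $y$ of probability at most $\sqrt{p_j}$,
$$\mathbb P(v\in X_j\mid Y=y)\lesssim\sqrt{p_j}\,n^{59\varepsilon}.\tag{4}$$

Define a Markov chain as follows. Draw $(\hat\sigma,\hat R)$ with the law of $(\sigma,R)$, and put $\hat Y_0=(\hat\sigma,g'(\hat R))$. Given $\hat Y_{j-1}=y$, draw $\hat X_j$ with the law of $X_j$ given $Y_{j-1}=y$, and add $g'(\hat X_j)$ to the state. By induction, $(\hat Y_{j-1},\hat X_j)$ has the law of $(Y_{j-1},X_j)$. In particular, the two final states have the same law.

Given $\omega_1,\dots,\omega_a$, run these $a$ chains independently, each conditioned to end in the true final state. Unconditionally, each still has the law of its Markov chain. Let $F$ consist of all the cells $\hat R$ and $\hat X_j$. Equality of the final states gives the first property of the Claim, and equality of the marginals gives the second.

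Whp $|F|\le t^2$. Given $\hat Y_{j-1}$, the cell $\hat X_j$ is independent of $\hat R$. Given $\hat Y_j$, it is independent of the later cells of its chain and of the other chains. By (4), the probability that some $\hat X_j$ shares a vertex outside $Z_1$ with another member of $F$ is at most
$$o(1)+(\log n)^{O(1)}\,t^2n^{59\varepsilon}\sum_j\sqrt{p_j}=o(1).$$
Each non-blank $\hat X_j$ has a vertex outside $Z_1$, and the cells $\hat R$ come from disjoint ranges. So whp $F$ is a set. Its degrees are then at most $3a$ on $Z_1$ and at most $a$ elsewhere. This proves the Claim.

Write each $m_i$ as a sum of 2's and 3's, and apply the Claim independently to each summand. This gives $\omega_1,\dots,\omega_m$ and a combined multiset, which we again call $F$. It has degree $k$ on $Z_0$. Whp it is a set, because $\sum_e\pi(e)^2=O(n^{2\varepsilon-\gamma})$.

Each application meets a given vertex outside $Z_0$ with probability $\lesssim n^{-\varepsilon}$. So whp no such vertex is met by more than $2/\varepsilon$ applications, and $F$ has degrees at most $18/\varepsilon$ outside $Z_0$.

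### Step 4. Choosing the live cells

Make the following choices, independently of each other and of Step 3.

(a) For each $z\in Z'$, draw a switch $e-f$ with $e$ and $f$ independent of law $\mu_z$.

(b) For each live non-single $e$, with probability $w(e)$ draw a switch $e-\sum f_z$, with the $f_z$ independent of laws $\mu_z$.

(c) Draw each live non-single $e$ with probability $W(e)-w(e)/2$.

(d) At each $z\in Z'$, draw $k-1$ singles with law proportional to $W-\mu_z$.

Each live cell $e$ is drawn $\lesssim w(e)$ times in expectation. So whp all drawn cells are distinct.

The expected number of draws involving a given vertex of $H$ is $\lesssim n^{\varepsilon-\gamma}$. The same bound holds for draws of types (b) and (c) at a given vertex of $Z'$. By independence, whp all these numbers are at most $4/\gamma$. These bounds and the bound $18/\varepsilon$ do not depend on $m$, so we may assume that $k$ is much larger than all of them.

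At each $z\in Z'$, discard the first few singles of type (d): one for each cell of $F$ at $z$, and one for each draw of type (b) or (c) at $z$.

Write the drawn switches as $s_i=e_i-f_i$, where $f_i$ is the sum of the negative cells. For a vector $x=(x_i)$, let $N(x)$ be the sum of $F$, the cells of type (c), the remaining cells of type (d), and $\sum_i(f_i+x_is_i)$. Whp every 0–1 vector $x$ gives a set satisfying conclusion 1. By Markov's inequality, with probability at least $0.9$ all of these sets satisfy conclusion 4.

It remains to find a 0–1 vector $x$ with
$$g\Big(\sum x_is_i\Big)=g(y),\qquad\text{where } y=\sum_jN_{\omega_j}-N(0).$$
Obtain $y'$ from $y$ by replacing each special cell $e$ by $\sum_{z\in e\cap Z'}b_z$. Then $y'$ is supported on live cells, $\partial y'=0$ on $Z$, and $g(y')=g(y)$ by the Claim. We show that whp
$$\sum_i\langle\theta(s_i)\rangle^2\ge\log^2n\quad\text{for all non-tame }\theta,\tag{5}$$
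$$\sum_i|u\cdot s_i|\ge\|u\|_w/5\quad\text{for all }u\in\mathcal U,\tag{6}$$
$$\Big\|y'-\tfrac12\sum_is_i\Big\|_*=o(1).\tag{7}$$

Each switch $s$ is drawn with probability at least $\nu(s)/4$. Since (I) does not apply, Chernoff's bound gives (5).

Now fix $u$ with $\|u\|_w=1$. Since (II) does not apply, the drawn cells with $\ell>n^{-\varepsilon}$ have expected total $|u|$-value $\lesssim n^{-\varepsilon}$. If we set $u$ to zero on those cells, every draw contributes $O(n^{-\varepsilon})$, while the expected total absolute contribution is $\lesssim1$. So the sums of independent terms considered below have variance $\lesssim n^{-\varepsilon}$ after this change, and whp they are within $o(1)$ of their means.

The sum in (6) has mean at least $1/4$ by (2). Applying concentration to the Auerbach basis and to a fine net of bounded size gives (6).

For (7), consider the discarded singles, the negative cells of type (b), and the cells $b_z$ introduced in $y'$. Their expected number at each $z\in Z'$ is $\lesssim n^{-\varepsilon}$. Their expected total $\ell$-value is therefore
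$$\lesssim n^{-\varepsilon}\sum_z\mathbb E_{\mu_z}\ell\le dn^{-\varepsilon},$$
so whp they can be neglected. Before discarding, and without the negative cells of type (b), the live part of $N(\frac12)$ is a sum of independent terms. Its mean differs from $W$ pointwise by $\lesssim n^{-\varepsilon}w$. Concentration for the Auerbach basis, together with (3), now gives (7).

Fix an outcome with all these properties. By (6) and the separation theorem, the sums $\sum t_is_i$ with $|t_i|\le1/4$ fill a ball of radius $1/20$ in the dual of $\mathcal U$. By (7), there are therefore $p_i\in[1/4,3/4]$ with
$$u\cdot y'=\sum_ip_i\,u\cdot s_i\qquad(u\in\mathcal U).\tag{8}$$
Choose the $x_i\in\{0,1\}$ independently with means $p_i$. We finish by Fourier inversion, in the spirit of Kuperberg, Lovett and Peled [9]:
$$|G|\;\mathbb P\Big(g\big(\textstyle\sum x_is_i\big)=g(y')\Big)=\sum_\theta e^{-2\pi \mathrm i\theta(y')}\prod_i\big(1-p_i+p_ie^{2\pi \mathrm i\theta(s_i)}\big).$$
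The characters with $\sum_i\langle\theta(s_i)\rangle^2\ge\log^2n$ contribute $o(1)$ in total. All other characters are tame, by (5). For each of them, (1), (8) and Taylor expansion show that the term has argument
$$O\Big(\sum_i|u_\theta\cdot s_i|^3\Big)=O(n^{-\varepsilon}\log^2n).$$
These terms therefore have positive real part, and the trivial character contributes $1$. The probability is positive, which gives conclusion 2. ∎

## 5. The circle obstruction

In this section $\mathbb E$ denotes the average over cells, and $F_v$ denotes the mean of a function $F$ on the line of $v$. If $f$ has all line means zero, then $f\cdot x_\omega/n=-f(\omega)$. The next lemma compares this value with the values attained by fractional 2-plexes.

**Lemma 12.** Let $f:E\to\mathbb R$ be nonzero with all line means zero, and let $\eta\ge1/n$ be sufficiently small. Let $[a,a+\lambda]$ be the set of values of $\mathbb E[wf]$, as $w:E\to[0,1/\eta]$ ranges over the functions with all line means $2$. Then $0\in[a,a+\lambda]$ and $\mathbb E|f|\le3\lambda/2$, and one of the following holds:

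(i) $\mathbb E|f|=O(\sqrt\eta\,\lambda)$;

(ii) at least $\eta n^2/2$ cells satisfy $a+\eta\lambda<-f<a+(1-\eta)\lambda$;

(iii) on some set of at least $\eta n^2/2$ cells, $|f|\le10^4\lambda$ and the mean of $-f$ is within $\lambda/10$ of $a+\lambda/2$.

*Proof.* For $e=(r,c,s)$ put
$$F^\sharp(e)=F_r+F_c+F_s-F(e),\qquad \Pi F=2\mathbb EF-F^\sharp .$$
The map $\sharp$ is self-adjoint. The map $\Pi$ is the orthogonal projection onto the functions with zero line means, and it has norm at most $6$ on $L^1$ and on $L^\infty$. The choices $w=2$ and $w=2\pm\frac13\Pi(\operatorname{sign}f)$ prove the first two assertions. Scale so that $\lambda=1$, and put $M=10^4$.

Let
$$\Omega^+=\{a+\eta<-f\le M\},\qquad\Omega^-=\{-M\le-f<a+1-\eta\}.$$
Suppose both have density at least $\eta$. If their intersection has density at least $\eta/2$, then (ii) holds. Otherwise take $\lceil\eta n^2/2\rceil$ cells of $\Omega^+\setminus\Omega^-$ and exchange them one at a time for cells of $\Omega^-\setminus\Omega^+$. At some stage (iii) holds. So, negating $f$ if necessary, we may assume that $\Omega^+$ has density less than $\eta$. We prove (i).

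By linear programming duality there is a function $g(r,c,s)=g_1(r)+g_2(c)+g_3(s)$ such that $F=f-g$ satisfies
$$a=2\mathbb Eg-\beta,\qquad\text{where }\beta=\eta^{-1}\mathbb EF^- .$$
Here $F^+$ and $F^-$ are the positive and negative parts of $F$. Thus $2\mathbb EF=-a-\beta$ and $F^\sharp=-f-a-\beta$. From $\mathbb EF\ge-\eta\beta$ we get $\beta\le2$. Hence $\mathbb EF^-\le2\eta$ and $\mathbb E|F|\le1$.

Call a cell *low* if $-f\le a+\eta$. The low cells have density at least $0.999$. Let $L$ be the set of vertices whose lines are at least $90\%$ low. It contains at least $99\%$ of each part. Let $p$ be the indicator of the low cells inside $L$. Then $p_v\ge0.88$ on $L$. So $0\le p^\sharp\le3$, and $p^\sharp\ge1/2$ on the cells meeting $L$. Therefore
$$\tfrac12\mathbb E[F^+;\ e\text{ meets }L]-6\eta\le\mathbb E[p^\sharp F]=\mathbb E[pF^\sharp]\le(\eta-\beta)\mathbb Ep .$$
It follows that $\beta=O(\eta)$ and $\mathbb E[|F|;\ e\text{ meets }L]=O(\eta)$.

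For a cell $e=vv'v''$ with $v',v''\in L$ we have
$$-f(e)=a+F_v+\big(\beta+F_{v'}+F_{v''}-F(e)\big).$$
Over such cells, the bracket has mean absolute value $O(\eta)$. If $2\sqrt\eta\le F_v\le M/2$, then either $e\in\Omega^+$ or the bracket has modulus at least $\sqrt\eta$. At least $98\%$ of the cells through any $v$ have their other two vertices in $L$. Hence only $O(\sqrt\eta\,n)$ vertices satisfy $2\sqrt\eta\le F_v\le M/2$.

Let $A=\{v:F_v>M/2\}$, and let $q$ be the indicator of the cells inside $A$. Summing over the lines of the vertices outside $A$ gives $\mathbb E[(1-q)F^+]=O(\sqrt\eta)$. Thus
$$\mathbb E|F|\le\mathbb E[qF]+O(\sqrt\eta).$$
The set $A$ has density at most $\sigma=2\mathbb E|F|/M$ in each part, so $q_v\le\sigma$ for all $v$. The function $w=2+\Pi q/(2\sigma+4\eta)$ is therefore admissible. Since $\mathbb E[wf]\le1$, we get $\mathbb E[F\,\Pi q]\le2\sigma+4\eta$, and so $\mathbb E[qF]\le7\sigma+4\eta$. Hence
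$$\mathbb E|F|\le14\,\mathbb E|F|/M+O(\sqrt\eta).$$
So $\mathbb E|F|=O(\sqrt\eta)$, and (i) follows from $f=\Pi F$. ∎

## 6. Proofs of the theorems

For dense $H$, define a homomorphism $\mathrm{cl}:\mathbb Z^V\to G_H$. It sends $v\in V_H$ to the class of $v-o_v$, with $o_v$ as in Lemma 4, and it sends $Z$ to zero. A balanced vector on $V_H$ lies in $\Lambda_H$ exactly when $\mathrm{cl}$ vanishes on it.

Suppose $N$ comes from Proposition 11, where $g$ has $\mathrm{cl}\circ\partial$ as a coordinate. Put $b=k-\partial N$. Then
$$b=\sum_j\partial(x_{\omega_j}-N_{\omega_j})+\partial\Big(\sum_jN_{\omega_j}-N\Big).\tag{9}$$
Each $x_{\omega_j}-N_{\omega_j}$ is supported on $E_H$. The last term is balanced, is supported on $V_H$, and is killed by $\mathrm{cl}$. So $b\in\Lambda_H$. Also $1\le b\le k$ on $V_H$. If $b=\partial M$ for a set $M\subseteq E_H$, then $M\cup N$ is a $k$-plex.

### Proof of Theorem 1

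Let $k=2m$. We use Proposition 11 for only two absolute values of $\gamma$, and we take $m\ge10^5m_0(\gamma)$ for both.

**A sufficient condition.** Suppose some $H$ is $n^{-\gamma}$-dense and $n^{1-\alpha}$-robust, where $0<\gamma<\alpha<c_0/4$. Suppose also that $D(H)\le n^{1-\alpha'}$ for a fixed $\alpha'>\alpha$. Then there is a $k$-plex.

To see this, apply Proposition 11 with $\Omega=E_H$, $G=G_H$, $g=\mathrm{cl}\circ\partial$, $h=1$ and $\psi=0$. It gives $|N|\lesssim n^{1-\gamma+\varepsilon}$. Take $Y$ from Lemma 9 with $\alpha<\beta<\min(\alpha',c_0/4)$. Lemma 10, with $w^*=k/n$, $\eta=1$ and $\xi=n^{-\gamma/2}$, gives weights with $\partial w=b-Y$. The first alternative of Lemma 9 gives $M$.

**The general case.** Put
$$\alpha=c_0/100,\qquad\gamma=\alpha/2,\qquad\varepsilon=\gamma/1000,\qquad\eta=n^{-\varepsilon/2}.$$
By Lemma 6, deleting a set $Z$ of $\lesssim n^{1-\alpha}$ vertices from the square leaves an $n^{1-\alpha}$-robust $H$, which is $n^{-\gamma}$-dense. By the sufficient condition we may assume $D>n^{1-\alpha-\varepsilon/20}$. Then $|G_H|\lesssim n^{\alpha+\varepsilon/20}$ by Lemma 5(2).

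Extend $\delta$ by zero to $E$ and put $f=n\delta$. All line means of $f$ are zero.

*Case A: $\mathbb E|f|\le\eta^{1/3}$.* Put $\zeta=\varepsilon/24$, so that $\eta^{1/3}=n^{-4\zeta}$. Delete from $H$ the at most $n^{2-2\zeta}$ cells with $|f|>n^{-2\zeta}$. Delete also the at most $3n^{1-\zeta}$ vertices that lie in more than $n^{1-\zeta}$ of these cells. Then apply Lemma 6. We obtain $H'\subseteq H$ that is $n^{-\zeta/2}$-dense and $n^{1-\zeta}$-robust.

By Lemmas 5(3) and 3(b) for $H$, there are $\lfloor n^{3\zeta/2}\rfloor$ tokens in $\Lambda_H$, supported on $V_{H'}$, whose $\vartheta$-values are at mutual distance at least $n^{-3\zeta/2}/2$.

Suppose two of them differ by an element of $\Lambda_{H'}$. By Lemma 5 for $H'$, that element is $\partial x$, with $x$ supported on $E_{H'}$ and $|x|\lesssim n$. Then $|\delta\cdot x|\lesssim n^{-2\zeta}$, a contradiction. Hence $|G_{H'}|\ge\lfloor n^{3\zeta/2}\rfloor$, and so $D(H')\lesssim n^{1-3\zeta/2}$. The sufficient condition applies to $H'$.

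*Case B: $\mathbb E|f|>\eta^{1/3}$.* Apply Lemma 12. We have $\lambda\ge\eta^{1/3}/2$, so $\eta\lambda\ge n^{-2\varepsilon/3}/2$.

If $\lambda\ge1$, take $\Omega=E_H$ and $\psi=0$. If $\lambda<1$, then (i) fails. In that case let $\Omega$ be the part in $E_H$ of the set given by (ii) or (iii), and put $\psi=f/(10^4\lambda)$. Passing to $E_H$ loses only a proportion $o(1)$ of that set.

Since $\mathbb R/\mathbb Z$ is divisible, $\vartheta$ extends to $\mathbb Z^V$. Put $Q=\lceil n^{1-\alpha+0.9\varepsilon}\rceil$ and $G=G_H\times(Q^{-1}\mathbb Z/\mathbb Z)$, so that $|G|\le n^{1+\varepsilon}$. Let $g(e)$ consist of $\mathrm{cl}(\partial e)$ and a nearest point of $Q^{-1}\mathbb Z/\mathbb Z$ to $\vartheta(\partial e)$. Put
$$h(e)=\sum_{v\in e\cap V_H}\ \sum_{e'\ni v}|\delta(e')| .$$
As $|\delta|=n\,\mathbb E|f|=O(n\lambda)$, we have $h(E_0)=O(n^{2-\gamma}\lambda)$.

Apply Proposition 11, obtaining $N$ with $h(N)\lesssim n^{1+\varepsilon-\gamma}\lambda$. Take $Y$ and $t_0$ from Lemma 9 with $\beta=c_0/4$. Then $\rho/D\le n^{-c_0/5}$.

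Every cell of $E_0$ meets $Z$, so $N$ and the $N_{\omega_j}$ have $O(|Z|)$ cells. The total rounding error in $g$ is therefore $\lesssim n^{-0.9\varepsilon}$. By (9) and $\delta\cdot x_\omega=-f(\omega)$,
$$\vartheta(b)-t_0\equiv-\sum_jf(\omega_j)+o(\eta\lambda)\pmod1 .$$
Consequently there is a real $t\equiv\vartheta(b)-t_0$ with
$$a+\tfrac23\eta\lambda\le t/m\le a+\lambda-\tfrac23\eta\lambda .$$
If $\lambda\ge1$, this holds because the permitted interval for $t$ has length greater than one. In case (ii) it follows from the definition of $\Omega$. In case (iii) it follows from conclusion 3 of Proposition 11 and our choice of $m$.

Take functions $w$ attaining the two ends of $[a,a+\lambda]$, and replace each by
$$w^*=\frac mn\big((1-\eta/2)w+\eta\big).$$
Both satisfy the hypotheses of Lemma 10. Their values of $\delta\cdot w^*/m$ are within $\eta\lambda/2$ of $a$ and $a+\lambda$ respectively.

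Apply Lemma 10 to each, with $b'=b-Y$ and $\xi=n^{-\gamma}$, and with $T$ the union of $Y$ and the vertices of $H$ met by $N$. The resulting change in $\delta\cdot w^*$ is
$$O\Big(\frac{n^{-\gamma}|\delta|+h(N)+n|Y||\delta|_\infty}{\eta n}\Big)\lesssim\eta^{-1}\big(n^{\varepsilon-\gamma}\lambda+\rho/D\big),$$
which is $o(\eta\lambda)$. So the two resulting weight functions have $\delta$-sums on opposite sides of $t$. Some convex combination $w$ of them has $\delta\cdot w=t$. The second alternative of Lemma 9 gives $M$, and $M\cup N$ is a $k$-plex. ∎

### Proof of Theorem 2

Apply Lemma 6 to the whole square with $\kappa=n^{1-1.1\alpha}$. We obtain $H$ with $|Z|\le n^{1-\alpha}$.

Suppose $G_H\ne0$. Some character of $G_H$ takes a value at distance at least $1/3$ from zero, and every class contains a token. Compose this character with $\mathrm{cl}$ to obtain $\theta$.

Suppose $D>n^{1-1.5\alpha}$. Take $\theta$ to be an extension of $\vartheta$. The bound on cells follows from $|\delta|_\infty\lesssim1/D$. Lemmas 5(3) and 3(b) supply $p$ and $q$.

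In the remaining case, take $Y$ from Lemma 9 with $k=1$ and $\beta=1.2\alpha$. Greedily cover $Z$ by a matching $N$ of singles that avoids $Y$. Then $b=1-\partial N$ is balanced and supported on $V_H$, so it lies in $\Lambda_H$ because $G_H=0$. Lemma 10, with $w^*=1/n$, $\eta=1$ and $\xi=n^{-\alpha/2}$, supplies the weights for Lemma 9. That lemma extends $N$ to a transversal, contrary to the hypothesis. ∎

## References

1. R. A. Bailey, P. J. Cameron, A. L. Gavrilyuk and S. V. Goryainov, *Equitable partitions of Latin-square graphs*, arXiv:1802.01001.
2. C. Bowtell and R. Montgomery, *Almost every Latin square has a decomposition into transversals*, arXiv:2501.05438.
3. J. Dunagan and S. Vempala, *Optimal outlier removal in high-dimensional spaces*, J. Comput. System Sci. 68 (2004).
4. S. Eberhard, F. Manners and R. Mrazović, *Transversals in quasirandom latin squares*, arXiv:2209.02180.
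5. J. Egan and I. M. Wanless, *Indivisible partitions of latin squares*, J. Statist. Plann. Inference 141 (2011).
6. S. Ehard, S. Glock and F. Joos, *Pseudorandom hypergraph matchings*, arXiv:1907.09946.
7. O. Janzer, *Rainbow Turán number of even cycles, repeated patterns and blow-ups of cycles*, Israel J. Math. 253 (2023).
8. P. Keevash, A. Pokrovskiy, B. Sudakov and L. Yepremyan, *New bounds for Ryser's conjecture and related problems*, arXiv:2005.00526.
9. G. Kuperberg, S. Lovett and R. Peled, *Probabilistic existence of regular combinatorial structures*, Geom. Funct. Anal. 27 (2017).
10. M. Kwan, *Almost all Steiner triple systems have perfect matchings*, arXiv:1611.02246.
11. R. Montgomery, *A proof of the Ryser–Brualdi–Stein conjecture for large even n*, arXiv:2310.19779.
12. R. Montgomery, *Transversals in Latin squares*, arXiv:2406.19873.
13. K. Pula, *A generalization of plexes of Latin squares*, arXiv:1008.0176.
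14. L. G. Valiant, *Graph-theoretic properties in computational complexity*, J. Comput. System Sci. 13 (1976).
15. I. M. Wanless, *A generalisation of transversals for Latin squares*, Electron. J. Combin. 9 (2002), R12.
16. I. M. Wanless, *Transversals in Latin squares*, arXiv:0903.5142.
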